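\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\epf}{$\square$\medskip}
\newcommand{\rmk}{\medskip\noindent\textbf{Remark:} }

\begin{document}

\title{Periodicity in the modular representation theory of finite classical groups}
\author{Claude}
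\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the categories of small representations of the finite general linear, unitary, symplectic and orthogonal groups, in any non-defining characteristic $\ell$, are eventually periodic in the rank, compatibly with tensor products. The pre-Tannakian categories that Deligne's ultrafilter construction attaches to these groups depend only on the $\ell$-adic limit of $q^n$, and this parameter is sharp. We deduce periodicity results for decomposition numbers, for $\ell$-ranks of incidence matrices, and for the cohomology of finitely generated $VIC$- and $SI$-modules.
\end{abstract}

\section*{Introduction}

Let $G_n$ be $GL_n(q)$, or a finite unitary, symplectic or orthogonal group of Witt index $n$, and let $\ell$ be a prime not dividing $q$. Let $X_n$ be the permutation module on vectors in characteristic $\ell$, together with the Weil representation and its dual when these exist. We write $\Rep(G_n)^{\le r}$ for the category of subquotients of finite direct sums of copies of $X_n^{\otimes r}$, and we ask how it changes as $n$ grows with $r$ fixed. The closest earlier results are the following.

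\begin{itemize}
\item For symmetric groups, Harman \cite{Harman} constructed equivalences between analogous categories, with period a power of the characteristic. He used them to prove Deligne's conjecture that an ultraproduct of these categories depends only on the $\ell$-adic limit of $n$. Periodicity had been found earlier by Nagpal \cite{Nagpal} for the cohomology of $FI$-modules, and by Ajtai \cite{Ajtai} for symmetric systems of linear equations.

\item For $GL_n(q)$ in non-defining characteristic, Nagpal \cite{NagpalVI} classified the irreducible generic $VI$-modules (see also \cite{Ganapathy}). Nagpal, Sam and Snowden \cite{NSS} showed that the cohomology of a finitely generated $VI$-module is eventually periodic.

\item Knop \cite{Knop} and Harman and Snowden \cite{HS} interpolated the additive categories of permutation modules for many families of groups.
\end{itemize}

One of the goals set in \cite[Section 3.4]{Harman} is to carry the theory over to other families of groups. Harman's proof first shows that the permutation modules behave periodically, and then recovers the abelian category from them using the Schur algebra. The second step is not available here. For unitary, symplectic and orthogonal groups the known reduction to $q$-Schur algebras requires $\ell$ to be a linear prime \cite{GH}. More seriously, we will see in Section \ref{deligne} that for symplectic groups the permutation modules do not determine the abelian category.

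Nevertheless periodicity holds. If $e$ is the order of $q$ modulo $\ell$, our main result reads: \emph{for every classical family and every $r$ there is an $a$ such that $\Rep(G_n)^{\le r}$ and $\Rep(G_{n'})^{\le r}$ are equivalent, compatibly with tensor products, whenever $n,n'\ge a$ and $n\equiv n'$ modulo $e\ell^a$.} There is no condition on $\ell$ beyond $\ell\nmid q$. The sections are arranged as follows:

\begin{itemize}
\item Section 1 sets up the groups and proves two finiteness statements about them.

\item Section 2 constructs ``isomorphisms up to degree $d$'' between vector spaces of different dimensions, and uses them to prove the main results, Theorems \ref{limit} and \ref{main}.

\item Section 3 applies these to decomposition numbers, incidence matrices and group cohomology, and proves the analog of Deligne's conjecture for the finite classical groups.
\end{itemize}

\noindent\textbf{Remark:} The idea of Section 2.1 comes from proof complexity. Beame and Riis \cite{BR} showed that no low degree Nullstellensatz identity over $\F_\ell$ can refute the existence of a bijection between two large sets whose sizes differ by a high power of $\ell$. Theorem \ref{pseudo} is a $q$-analog of this, and the block pattern in its proof is modeled on theirs. The passage from such a statement to an equivalence of categories adapts the torsor of isomorphisms between two fiber functors \cite{Deligne}.

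\section{Notation and preliminary facts}

\subsection{The groups and their small representations}

Let $\F$ be the field with $q$ elements, of characteristic $p$. Let $k$ be a finite field of characteristic $\ell\ne p$ containing the $p$-th roots of unity, and fix a nontrivial character $\psi:\F\to k^\times$. Let $e$ be the order of $q$ modulo $\ell$.

Put $L_n=\F^n$. A \emph{classical family} is the sequence of isometry groups $G_n$ of the spaces
$$V_n=V_0\perp(L_n\oplus L_n^*)$$
in one of the following four cases.

\begin{itemize}
\item \emph{Linear.} Here $V_0=0$, and isometries preserve $L_n$, $L_n^*$ and the pairing between them. Thus $G_n=GL_n(q)$.

\item \emph{Symplectic.} Here $V_0=0$ and $\langle(x,\xi),(y,\eta)\rangle=\xi(y)-\eta(x)$.

\item \emph{Orthogonal.} Here $V_0$ is an anisotropic quadratic space with nondegenerate polar form, and $Q(v_0,x,\xi)=Q(v_0)+\xi(x)$.

\item \emph{Unitary.} Here $q$ is a square and $V_0$ is an anisotropic hermitian space. Scalars act on $L_n^*$ through the involution, and the form on $L_n\oplus L_n^*$ is $\eta(x)+\overline{\xi(y)}$.
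\end{itemize}

Let $\Emb(V_c,V_n)$ be the set of isometric embeddings. By Witt's theorem $G_n$ acts transitively on it. For $h\in G_c$ and $f\in\Emb(V_c,V_n)$, let $h_f\in G_n$ be the element acting as $fhf^{-1}$ on $f(V_c)$ and trivially on $f(V_c)^\perp$.

The $V_n$ and their embeddings form a category $\cC$, and a \emph{$\cC$-module} is a functor from $\cC$ to $k$-vector spaces. In the linear and symplectic cases $\cC$ is the category $VIC$ or $SI$ of \cite{PS}. In every case $\cC$ contains $VIC$, and $G_n$ contains $GL(L_n)$.

In the unitary case, and in the symplectic case with $q$ odd, $G_n$ has a Weil representation $\omega_n$ \cite{Gerardin}. We need two standard properties of its Schr\"odinger model.

\begin{itemize}
\item[(W1)] We have $\omega_n=\omega_0\otimes k[L_n]$. The Heisenberg operators $\rho(v)$, $v\in V_n$, form a basis of $\End(\omega_n)$ and satisfy $g\rho(v)g^{-1}=\rho(gv)$ for $g\in G_n$. They are given by
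$$\rho(v_0,x,\xi)(z\otimes[y])=\kappa\,\rho(v_0)z\otimes[x+y],$$
where the scalar $\kappa$ depends only on $v_0$, $\xi(x)$ and $\xi(y)$.

\item[(W2)] The group $G_c$ and the operators $\rho(v)$, $v\in V_c$, act on $\omega_n=\omega_c\otimes k[L_{n-c}]$ through the first factor.
\end{itemize}

In these cases put $X_n=k[V_n]\oplus\omega_n\oplus\omega_n^*$, and in the others put $X_n=k[V_n]$. This module is self-dual and has a trivial summand. As above, $\Rep(G_n)^{\le r}$ is the full subcategory of subquotients of finite direct sums of copies of $X_n^{\otimes r}$.

\subsection{Uniform matrices and stable families}

A \emph{coordinate set} $Y$ is a sequence $Y_n$ given by a fixed finite disjoint union of sets $L_n^a\times(L_n^*)^b$. The set $V_n$ is a coordinate set, and so is the standard basis of $X_n^{\otimes r}$. The \emph{type} of a point of $Y_n$ records its component, the linear relations among its vectors, the linear relations among its covectors, and the values of its covectors on its vectors. There are finitely many types.

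A sequence of linear maps $T:k[Y_n]\to k[Z_n]$ is a \emph{uniform matrix} if the entry $T(z,y)$ depends only on the type of $(z,y)$, and not on $n$. A \emph{Hecke operator} is a uniform matrix between direct sums of tensor powers of $X_n$ which is $G_n$-equivariant for all $n$. We regard $\Emb(V_c,V_n)$ as a subset of a power of $V_n$. It is a union of types.

\begin{lemma}\label{action}
For $h\in G_c$, the operator $[f]\otimes x\mapsto[f]\otimes h_fx$ on $k[\Emb(V_c,V_n)]\otimes X_n$ is uniform.
\end{lemma}

\pf For $v\in V_n$, write the orthogonal projection of $v$ onto $f(V_c)$ as $f(w)$. Then $w$ depends only on the type of $(f,v)$, and $h_fv=v+f(hw-w)$. This handles $k[V_n]$.

On $\omega_c$ write $h=\sum_{v\in V_c}a_v\rho(v)$. By (W2) the same formula holds on $\omega_n$. Conjugating by an element of $G_n$ which extends $f$ gives $h_f=\sum a_v\rho(f(v))$, and this is uniform by (W1). For $\omega_n^*$, take the transpose of the matrix for $h^{-1}$. \epf

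A \emph{stable family} is a sequence of $G_n$-modules $N_n/N'_n$, where $N'_n\subset N_n\subset(X_n^{\otimes r})^{\oplus s}$ are $G_n$-submodules which are images of uniform matrices.

\begin{proposition}\label{stable}
Every $VIC$-submodule of $k[Y]$, for $Y$ a coordinate set, is the image of a uniform matrix. Every finitely generated $\cC$-module is a stable family, and its submodules are finitely generated.
\end{proposition}

\pf The $VIC$-module $k[Y]$ is finitely generated, since there are finitely many types. Putman and Sam \cite{PS} proved that submodules of finitely generated $VIC$-modules are finitely generated. The submodule generated by $z\in k[Y_c]$ is the image of the uniform matrix $[\varphi]\mapsto\varphi_*z$, where $\varphi$ runs over the $VIC$-morphisms from rank $c$ to rank $n$. This proves the first claim. The rest follows because a finitely generated $\cC$-module is a quotient of a finite sum of modules $k[\Emb(V_c,-)]$. \epf

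\subsection{Bounded length}

A $VI$-module is a functor on finite dimensional $\F$-vector spaces and injective linear maps. For a simple $kGL_r(q)$-module $\sigma$, let $I(\sigma)$ be the $VI$-module
$$I(\sigma)_n=k[\mathrm{Inj}(\F^r,L_n)]\otimes_{GL_r(q)}\sigma.$$

\begin{theorem}\textbf{(Nagpal \cite{NagpalVI}, see also \cite{Ganapathy})}\label{nagpal}
Over any field of characteristic different from $p$, consider finitely generated $VI$-modules modulo those which vanish for large $n$. In this category $I(\sigma)$ has finite length and simple socle. The socle is the intersection of the kernels of the maps to modules generated in degrees less than $r$.
\end{theorem}

In particular, let $r\ge1$ and let $H$ be a nonzero $VI$-submodule of $I(\sigma)$. Then for large $n$ the module $I(\sigma)_n/H_n$ is a subquotient of a fixed number of copies of $k[L_n^{r-1}]$. We combine this with an argument in the style of James's submodule theorem \cite{James}.

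\begin{proposition}\label{length}
Fix $r$.
\begin{enumerate}
\item The length of $X_n^{\otimes r}$, over $k$ or over $\bar k$, is bounded independently of $n$.
\item For large $n$, the class of each composition factor of the $GL_n(q)$-module $k[L_n^r]$ is an integer combination of classes $[I(\sigma)_n]$, where $\sigma$ is a simple $kGL_j(q)$-module and $j\le r$.
\end{enumerate}
\end{proposition}

\pf The argument is the same over $k$ and $\bar k$. The Fourier transform gives $k[L_n^*]\cong k[L_n]$. By (W1), $GL(L_n)$ acts on $\omega_n$ by permutation matrices up to a character. So for part 1 it suffices to bound the length of $k[L_n^r]$ over $GL(L_n)$. This module has a filtration of fixed length by modules $I(\sigma)_n$ with $j\le r$. By induction on $r$, both parts follow from this claim: if $\sigma$ is a simple $GL_r(q)$-module and $r\ge1$, then all composition factors of $I(\sigma)_n$ but at most one occur, with multiplicity, in a fixed number of copies of $k[L_n^{r-1}]$.

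Write $L_n=B\oplus B'\oplus C$ with $B=B'=\F^r$. The subgroup $\Hom(B'\oplus C,B)$ of $GL(L_n)$ has the character $u\mapsto\psi(\mathrm{tr}\,u|_{B'})$. Let $\epsilon$ be the corresponding idempotent. The character is trivial on the stabilizer of $f\in\mathrm{Inj}(\F^r,L_n)$ exactly when the projection of $f$ to $B'\oplus C$ has image $B'$. So $\epsilon\,k[\mathrm{Inj}(\F^r,L_n)]$ has the basis $\epsilon[f]$, where $f$ runs over the isomorphisms $\F^r\to B'$. These vectors are supported in $B\oplus B'$ and do not depend on $n$. Thus $\epsilon I(\sigma)_n$ generates the $n$-th term $H_n$ of a nonzero $VI$-submodule. Moreover $\epsilon I(\sigma)_n\cong\sigma$ as a module for $GL_r(q)$ acting diagonally on $B\oplus B'$.

It follows that $\epsilon$ kills every proper submodule of $H_n$. Define $H'_n\subset I(\sigma^*)_n=I(\sigma)_n^*$ in the same way using the inverse character. Then every proper submodule of $H_n$ lies in
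$$(H'_n)^\perp\cong(I(\sigma^*)_n/H'_n)^*.$$
The claim follows by applying Theorem \ref{nagpal} to $H$ and $H'$. \epf

\subsection{Elements of bounded support}

Call $S\subset V_n$ a \emph{summand of rank $s$} if it is the image of an embedding of $V_s$. Let $G(S)\subset G_n$ be the subgroup acting trivially on $S^\perp$. For a $kG_n$-module $K$ and $c\le n$, consider the double complex
$$C^c_{a,b}(K)=\bigoplus_{S_0\subsetneq\dots\subsetneq S_a}k[G(S_0)^b]\otimes K,$$
where the sum is over chains of summands of rank at most $c$. One differential is that of the bar complex of $G(S_0)$. The other is the alternating sum of the maps omitting one $S_j$. The total complex maps to the bar complex of $G_n$.

\begin{proposition}\label{bar}
For every $i\ge0$ there is a $c$ such that, for all $n\ge c$ and all $K$, the map $H_i(C^c(K))\to H_i(G_n,K)$ is an isomorphism. There is also a $c$ such that the elements $h_f$, with $h\in G_c$ and $f\in\Emb(V_c,V_n)$, generate $G_n$ for all $n\ge c$.
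\end{proposition}

\pf Say that a poset is \emph{$i$-acyclic} if its reduced homology over $k$ vanishes in degrees at most $i$. A \emph{hyperbolic subspace of rank $t$} is an isometric copy of $L_t\oplus L_t^*$. Let $\mathcal P_n$ be the poset of nonzero proper hyperbolic subspaces of $L_n\oplus L_n^*$. Let $\mathcal Q_n$ be the poset of pairs $(E,f)$, where $E\subset V_n$ is a nonzero hyperbolic subspace and $f:E\to V_n$ is an isometric embedding, ordered by extension.

We show by induction on $i$ that both posets are $i$-acyclic for large $n$. The case $i=-1$ is clear. Suppose $\mathcal P_t$ is $(i-1)$-acyclic for $t>b$. In either poset, the elements below an element of rank $t$ form a copy of $\mathcal P_t$. Hence $\tilde H_i$ is a quotient of $\tilde H_i$ of the subposet of elements of rank at most $b$. By Proposition \ref{stable} it is therefore a finitely generated $VIC$-module. On the other hand, if $H$ is the complement of $V_n$ in $V_{n+1}$, the inequalities
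$$(E,f)\le(E\perp H,f\perp\mathrm{id})\ge(H,\mathrm{id})$$
show that $\mathcal Q_n\to\mathcal Q_{n+1}$ is null-homotopic. The same holds for $\mathcal P_n$. So $\tilde H_i$ vanishes for large $n$.

Now let $\mathcal Z^c$ be the poset of pairs $(S,gG(S))$ with $S$ of rank at most $c$, ordered by inclusion. The poset $\mathcal Z^n$ has a largest element. By Witt's theorem, the elements below an element of rank $s$ form the opposite of $\mathcal Q_s$. So if $\mathcal Q_s$ is $i$-acyclic for all $s>c$, then $\mathcal Z^c$ is $i$-acyclic.

Let $G_n$ act on $\mathcal Z^c$ by translating cosets. Its chain groups are $\bigoplus k[G_n/G(S_0)]$, summed over chains $S_0\subsetneq\dots\subsetneq S_a$. By Shapiro's lemma $C^c(K)$ computes the equivariant homology of $\mathcal Z^c$ with coefficients in $K$, which gives the first statement. The second is the connectedness of $\mathcal Z^c$. \epf

\section{Periodicity}

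If $L_n$ and $L_{n'}$ were isomorphic, there would be nothing to prove. We will show that when $q^n$ and $q^{n'}$ are $\ell$-adically close, there is a substitute for an isomorphism which can be applied to boundedly many vectors at a time. Small representations cannot tell the difference.

\subsection{Pseudo-isomorphisms}

Let $L$ and $L'$ be finite dimensional $\F$-vector spaces. A \emph{partial isomorphism} is a linear isomorphism $\gamma:W\to W'$ between subspaces $W\subset L$ and $W'\subset L'$. Put $|\gamma|=\dim W$. Let $\theta$ be a $k$-valued function on the set of all partial isomorphisms. For $\tilde W\supset W$ of dimension $|\gamma|+1$, define the \emph{defect}
$$\partial\theta(\gamma,\tilde W)=\sum_{\tilde\gamma}\theta(\tilde\gamma)-\theta(\gamma),$$
where $\tilde\gamma$ runs over the partial isomorphisms with domain $\tilde W$ which extend $\gamma$. Define $\partial'\theta$ in the same way by enlarging the range.

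We call $\theta$ a \emph{pseudo-isomorphism of degree $d$} if $\theta(0)=1$ and both defects vanish whenever $|\gamma|<d$. The notion is symmetric in $L$ and $L'$. An isomorphism gives a pseudo-isomorphism of every degree, namely the indicator function of the set of its restrictions. Two pseudo-isomorphisms of degree $d$ can be composed by the rule
$$(\theta_2\theta_1)(\gamma)=\sum_{\gamma=\gamma_2\gamma_1}\theta_2(\gamma_2)\theta_1(\gamma_1).$$
To see that $\partial$ vanishes on the composite, sum first over the extensions of $\gamma_2$ and then over those of $\gamma_1$. For $\partial'$ use the opposite order.

We can also multiply along flags. Suppose we are given flags $0=L^{-1}\subset L^0\subset\dots\subset L^m=L$ and $0=L'^{-1}\subset\dots\subset L'^m=L'$, in which $\dim L^i$ and $\dim L'^i$ are divisible by $e$ for $i<m$. Call $\gamma$ \emph{adapted} if $\gamma(W\cap L^i)=W'\cap L'^i$ for all $i$. In that case it induces partial isomorphisms $\gr_i\gamma$ from $\gr_iL$ to $\gr_iL'$. Given functions $\theta_i$ on these, define their \emph{product} to be
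$$\theta(\gamma)=\prod_i\theta_i(\gr_i\gamma)$$
when $\gamma$ is adapted, and $0$ otherwise.

\begin{lemma}\label{flag}
If $\gamma$ is not adapted, then $\partial\theta(\gamma,\tilde W)=0$. If $\gamma$ is adapted and $i$ is the unique index with $\gr_i\tilde W\ne\gr_iW$, then
$$\partial\theta(\gamma,\tilde W)=\partial\theta_i(\gr_i\gamma,\gr_i\tilde W)\prod_{j\ne i}\theta_j(\gr_j\gamma).$$
The same holds for $\partial'$.
\end{lemma}

\pf A restriction of an adapted map is adapted, which gives the first claim. For the second, choose $x\in\tilde W\cap L^i$ whose class is not in $\gr_iW$. The adapted extensions of $\gamma$ are given by $x\mapsto x'$, where $x'\in L'^i$ has class outside $\gr_iW'$. They leave $\gr_j\gamma$ unchanged for $j\ne i$. Each extension of $\gr_i\gamma$ arises $|L'^{i-1}|$ times, and this number is $1$ in $k$. \epf

The numbers $|\gr_i\gamma|$ add up to $|\gamma|$, so the first nonzero defect of a product involves one factor at a time. We will arrange for each such contribution to occur exactly $\ell$ times.

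\begin{proposition}\label{step}
Let $M$ and $N$ have dimensions divisible by $e$. If there is a pseudo-isomorphism $\theta$ of degree $d$ from $M$ to $N$, then there is one of degree $d+1$ from $M^{\oplus(\ell+1)}\oplus N$ to $N^{\oplus(\ell+1)}\oplus M$.
\end{proposition}

\pf Label the copies of $M$ and $N$ by writing
$$L=M_0\oplus\dots\oplus M_\ell\oplus N_*,\qquad L'=N_0\oplus\dots\oplus N_\ell\oplus M_*.$$
Put $M_{\le i}=M_0\oplus\dots\oplus M_i$, and define $N_{\le i}$ similarly. For $0\le\alpha\le\ell$ consider the flags
$$(L^i,L'^i)=\begin{cases}(M_{\le i},\ N_{\le i})&\text{if }i<\alpha,\\ (M_{\le i}\oplus N_*,\ N_{\le i}\oplus M_*)&\text{if }i\ge\alpha.\end{cases}$$
Let $\Theta_\alpha$ be the product along these flags which uses $\theta$ in each position $i\ne\alpha$, and an actual isomorphism $M_\alpha\oplus N_*\to N_\alpha\oplus M_*$ in position $\alpha$. By Lemma \ref{flag} it is a pseudo-isomorphism of degree $d$.

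We compute its defect at a pair $(\gamma,\tilde W)$ with $|\gamma|=d$. Suppose that $\tilde W\subset M_{\le i}\oplus N_*$ projects injectively to $M_i$, and that $W'\subset N_{\le i}\oplus M_*$ projects injectively to $N_i$. In that case let $\delta_i(\gamma,\tilde W)$ be the value of $\partial\theta$ on the projected pair. Otherwise let it be $0$. Let $\chi$ be the indicator function of the condition that $\tilde W\subset M_{\le\ell}$ and $W'\subset N_{\le\ell}$. In Lemma \ref{flag} the defect can be nonzero only if $i\ne\alpha$ and $|\gr_i\gamma|=d$. Therefore
$$\partial\Theta_\alpha=\sum_{i<\alpha}\chi\,\delta_i+\sum_{i>\alpha}\delta_i.$$

Now average over the $p$-subgroup
$$\Hom(M_{\le\ell},N_*)\times\Hom(N_{\le\ell},M_*)\subset GL(L)\times GL(L').$$
Averaging commutes with $\partial$, and each $\delta_i$ is invariant. On the support of $\delta_i$ we have $\tilde W\cap N_*=0$ and $W'\cap M_*=0$. So the average of $\chi$ there is $|N|^{-(d+1)}|M|^{-d}$, which is $1$ in $k$. The average $\bar\Theta_\alpha$ of $\Theta_\alpha$ thus has defect $\sum_{i\ne\alpha}\delta_i$.

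Put $\Theta=\sum_\alpha\bar\Theta_\alpha$. Then $\Theta(0)=\ell+1=1$. Its defect vanishes for $|\gamma|<d$, and for $|\gamma|=d$ it equals $\ell\sum_i\delta_i=0$. The construction is symmetric in $L$ and $L'$, so the same is true of $\partial'\Theta$. \epf

\begin{theorem}\label{pseudo}
If $n,n'\ge e(\ell+2)^d$ and $n\equiv n'$ modulo $e\ell^d$, there is a pseudo-isomorphism of degree $d$ from $L_n$ to $L_{n'}$.
\end{theorem}

\pf There is one of degree $0$ from $\F^e$ to $0$. Proposition \ref{step} multiplies the sum of the two dimensions by $\ell+2$ and their difference by $\ell$. After $d$ steps we have one of degree $d$ from $L_{m+e\ell^d}$ to $L_m$, for some multiple $m\le e(\ell+2)^d$ of $e$. Its product with an identity map, placed last in a two-step flag, allows us to replace $m$ by any larger integer. Composing these gives the theorem. \epf

\subsection{A generic isomorphism}

Introduce a symbol $[\gamma]$ for each partial isomorphism from $L_n$ to $L_{n'}$. Let $[\gamma][\gamma']$ be the symbol of the smallest common extension of $\gamma$ and $\gamma'$, or $0$ if there is none. The symbols span a commutative $k$-algebra in which they are idempotent. Write $[x\mapsto x']$ for the symbol of the map $\F x\to\F x'$ taking $x$ to $x'$. This is $1$ if both vectors are zero, and is taken to be $0$ if just one is.

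Let $R_d$ be the span of the $[\gamma]$ with $|\gamma|\le d$, modulo the elements
$$[\gamma]\Big(\sum_{x'}[x\mapsto x']-1\Big),\qquad[\gamma]\Big(\sum_{x}[x\mapsto x']-1\Big)\qquad(|\gamma|<d).$$
There are natural maps $R_d\to R_{d+1}$ and $R_d\otimes R_{d'}\to R_{d+d'}$. A pseudo-isomorphism of degree $d$ defines a linear functional on $R_d$ taking $1$ to $1$.

Until the end of Section 2.3, fix an ultrafilter on the set of pairs $(n,n')$ along which
\begin{equation}\label{close}
n\to\infty,\qquad n'\to\infty,\qquad q^n-q^{n'}\to0\ \text{ in }\Z_\ell.
\end{equation}
The last condition says that for each $d$, almost all pairs are congruent modulo $e\ell^d$. Write $L,G,X,Y$ for the ultraproducts of $L_n,G_n,X_n,Y_n$, and use primes for $n'$. A set, function or subspace is \emph{internal} if it is an ultraproduct. Tensor products of internal vector spaces are formed term by term. We will use countable saturation: an internal set covered by an increasing sequence of internal subsets is equal to one of them.

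Let $R$ be the direct limit over $d$ of the ultraproducts of the $R_d$. It is a commutative $k$-algebra in which $b^{|k|}=b$ for all $b$. By Theorem \ref{pseudo}, \emph{$R$ is not the zero ring}. An internal family of elements of bounded degree can be summed term by term. By saturation, the image of the sum in $R$ depends only on the images of the summands. All sums below are of this kind.

\begin{proposition}\label{generic}
For each coordinate set $Y$ there is an internal matrix $u_Y=([y\mapsto y'])_{y'\in Y',y\in Y}$ over $R$, of bounded degree, such that:
\begin{enumerate}
\item $u_{Y\sqcup Z}=u_Y\oplus u_Z$ and $u_{Y\times Z}=u_Y\otimes u_Z$.
\item Every row and every column of $u_Y$ has sum $1$.
\item $[y\mapsto y']=0$ unless $y$ and $y'$ have the same type.
\item The transpose of $u_Y$ is its inverse, and $u_ZT=Tu_Y$ for every uniform matrix $T:k[Y]\to k[Z]$.
\end{enumerate}
\end{proposition}

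\pf The entries for $L$ are already defined. For $L^*$ put
$$[\xi\mapsto\xi']=q^{-n}\sum_{x,x'}\psi\big(\xi(x)-\xi'(x')\big)[x\mapsto x'],$$
and define the remaining $u_Y$ by part 1. By orthogonality of characters, the sum of this expression over $\xi$ is $1$, and its sum over $\xi'$ is $q^{n'-n}=1$. This gives part 2.

For $y\in L$, $y'\in L'$ and $a\in\F$ we have
$$[x\mapsto x'][y\mapsto y']=[x+ay\mapsto x'+ay'][y\mapsto y'].$$
So $[\xi\mapsto\xi'][y\mapsto y']$ is unchanged when multiplied by $\psi(a(\xi(y)-\xi'(y')))$. It therefore vanishes unless $\xi(y)=\xi'(y')$. Thus pairings are respected. Linear relations among vectors are respected by definition.

For covectors, suppose that $\sum a_j\xi_j=0$ while $\sum a_j\xi'_j(x')\ne0$ for some $x'$. Put $b=\prod_j[\xi_j\mapsto\xi'_j]$. For every $x$ there is a $j$ with $\xi_j(x)\ne\xi'_j(x')$, so $b=\sum_xb\,[x\mapsto x']=0$. The same argument works with the two sides exchanged. This proves part 3.

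By parts 2 and 3, the $(z',y)$ entry of $u_ZT$ is
$$\sum_{z,y'}[(z,y)\mapsto(z',y')]\,T(z,y)=\sum_{z,y'}[(z,y)\mapsto(z',y')]\,T(z',y'),$$
which is the $(z',y)$ entry of $Tu_Y$. Similarly $\sum_{y'}[(y_1,y_2)\mapsto(y',y')]$ is $1$ if $y_1=y_2$ and $0$ otherwise, and likewise with the sides exchanged. This proves part 4. \epf

\subsection{The equivalence in the limit}

Inside the ultraproduct of the categories of $kG_n$-modules, let $\cA$ be the full subcategory of subquotients of finite direct sums of tensor powers of $X$. Define $\cA'$ in the same way using $n'$. By Proposition \ref{length} these are pre-Tannakian over $k$. That is, they are rigid abelian symmetric tensor categories with $\End(\mathbf 1)=k$, in which objects have finite length and morphism spaces have finite dimension.

\begin{lemma}\label{embed}
Let $F$ be an exact fully faithful functor between abelian categories, and suppose that objects of the source have finite length. If $F$ takes simple objects to simple objects, its essential image is closed under subquotients.
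\end{lemma}

\pf This is standard; see \cite[Lemma 3.1.1]{CEO}. A nonzero subobject of $F(M)$ contains a simple one, which has the form $F(D)$. By fullness its inclusion comes from a map $D\to M$. Pass to $M/D$ and induct on the length. \epf

\begin{theorem}\label{limit}
There is a symmetric tensor equivalence $\Phi:\cA\to\cA'$ with an isomorphism $\Phi(X)\cong X'$ under which every Hecke operator corresponds to itself. Every $G_n$-stable image of a uniform matrix also corresponds to itself. In particular $\Phi((M_n))\cong(M_{n'})$ for every stable family $M$.
\end{theorem}

\pf We will embed both categories into the category of modules over one algebra $B$.

\medskip\noindent\emph{Step 1: The algebra.} Let $\cD$ be the tensor category generated by $X$ and $X'$ in the ultraproduct of the categories of $k[G_n\times G_{n'}]$-modules. It contains $\cA$ and $\cA'$, and its objects have finite length by Proposition \ref{length}. Let $u$ be the matrix of Proposition \ref{generic} for the basis of $X$. Consider the matrix valued function
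$$U(g,g')=g'^{-1}u\,g$$
on $G\times G'$. Let $A_d$ be the space of $R$-valued functions on $G\times G'$ which are internal linear combinations of products of at most $d$ entries of $U$ and $U^{-1}$. The group $G\times G'$ acts on $A_d$ by right translation.

By definition $A_d$ is a quotient of $\bigoplus_{j\le d}(X\otimes X'^*\oplus X^*\otimes X')^{\otimes j}$. By saturation the kernel is an increasing union of internal submodules, according to the degree in which a function vanishes. By finite length the kernel is itself internal. So $A_d$ is an object of $\cD$, and $A=\bigcup A_d$ is a commutative algebra in $\mathrm{Ind}\,\cD$. It is nonzero because $R$ is.

Let $B$ be the quotient of $A$ by a maximal proper ideal in $\mathrm{Ind}\,\cD$, and let $B_d$ be the image of $A_d$. Then $B$ is a simple object in the category of $B$-modules in $\mathrm{Ind}\,\cD$. Its endomorphism ring $B^{G\times G'}$ is thus a field. Every element satisfies $b^{|k|}=b$, so this field is $k$. The matrix $U$ is an equivariant isomorphism of $B$-modules
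\begin{equation}\label{iso}
U:B\otimes X\longrightarrow B\otimes X'.
\end{equation}

\medskip\noindent\emph{Step 2: The action of $G'$ on $B$ is determined by that of $G$.} Choose $c$ so that the elements $h_f$ with $h\in G_c$ generate $G_n$ (Proposition \ref{bar}). For $f\in\Emb(V_c,V)$ and $f'\in\Emb(V_c,V')$, let $U_{f',f}\in A$ be the function $(g,g')\mapsto[gf\mapsto g'f']$. By Proposition \ref{generic} we have $\sum_fU_{f',f}=1$. Lemma \ref{action} and Proposition \ref{generic} also give
$$[f\mapsto f']\,u\,h_f=[f\mapsto f']\,h_{f'}\,u.$$
Since $h_{gf}=gh_fg^{-1}$, it follows that $U_{f',f}\cdot h_{f'}^{-1}Uh_f=U_{f',f}\cdot U$. The corresponding identity for $U^{-1}$ follows as well. Hence
$$U_{f',f}\cdot(h_f,h_{f'})b=U_{f',f}\cdot b\qquad\text{for all }b\in A.$$
Replace $b$ by $(h_f^{-1},1)b$ and sum over $f$. We obtain, in $A$ and hence in $B$,
\begin{equation}\label{key}
(1,h_{f'})\,b=\sum_fU_{f',f}\cdot(h_f^{-1},1)\,b.
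\end{equation}

\medskip\noindent\emph{Step 3: The functor $B\otimes-$ is fully faithful on $\cA'$.} By (\ref{key}), each $h_{f'}$ acts trivially on the internal subspace $B_d^G$. So $G'$ acts trivially on it, and $B^G=k$. Since $G$ acts trivially on objects $M,N$ of $\cA'$, we get
$$\Hom_B(B\otimes M,B\otimes N)=(B\otimes M^*\otimes N)^{G\times G'}=(M^*\otimes N)^{G'}.$$

\medskip\noindent\emph{Step 4: It preserves simple objects.} Let $D\in\cA'$ be simple, and let $k'=\End(D)$, a finite extension of $k$. Let $N\subset B\otimes D$ be a $B$-submodule in $\mathrm{Ind}\,\cD$. It is stable under $G$ and under multiplication by $B$, so by (\ref{key}) it is stable under $h_{f'}\otimes1$. It is stable under the diagonal action of $G'$, and so also under $1\otimes h_{f'}$.

The internal subspace $N\cap(B_d\otimes D)$ is therefore stable under $G'$ acting on either factor. The group algebra of $G'$ acts on $D$, term by term, through all of $\End_{k'}(D)$. Hence $N=J\otimes_{k'}D$ for a $G\times G'$-stable ideal $J\subset B\otimes k'$. Since $B$ is simple with endomorphism ring $k$, we have $J=B\otimes J_0$ for a subspace $J_0\subset k'$. This subspace is an ideal of $k'$. So $N$ is $0$ or $B\otimes D$.

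\medskip\noindent\emph{Step 5: Conclusion.} The functor $B\otimes-$ is exact and symmetric monoidal. By Lemma \ref{embed} it identifies $\cA'$ with the category of subquotients of finite sums of the modules $B\otimes X'^{\otimes r}$. The same holds for $\cA$ by symmetry. By (\ref{iso}) the two images coincide, and this defines $\Phi$.

A Hecke operator commutes with the tensor powers of $u$ and with the group actions, so it commutes with the tensor powers of $U$. Finally let $N$ and $N'$ be the images of a uniform matrix on the two sides. Proposition \ref{generic} shows that $u$ and $u^{-1}$ carry these subspaces into each other. If they are stable under $G$ and $G'$, then so do $U$ and $U^{-1}$. Thus $U$ identifies $B\otimes N$ with $B\otimes N'$. \epf

\subsection{Back to finite rank}

\begin{theorem}\label{main}
Fix a classical family, an integer $r$, and finitely many stable families given as subquotients of sums of copies of $X_n^{\otimes r}$. There is an $a$ such that, for all $n,n'\ge a$ with $n\equiv n'$ modulo $e\ell^a$, there is a $k$-linear equivalence
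$$\Phi_{n,n'}:\Rep(G_n)^{\le r}\longrightarrow\Rep(G_{n'})^{\le r}$$
with the following properties.
\begin{enumerate}
\item $\Phi_{n,n'}(M_n)\cong M_{n'}$ for each of the given families $M$, and for $M=X^{\otimes s}$ with $s\le r$.
\item There are natural isomorphisms $\Phi_{n,n'}(M\otimes N)\cong\Phi_{n,n'}(M)\otimes\Phi_{n,n'}(N)$ for $M\in\Rep(G_n)^{\le s}$ and $N\in\Rep(G_n)^{\le r-s}$.
\end{enumerate}
\end{theorem}

\pf Suppose not. Choose a counterexample $(n,n')$ for each $a$, and a nonprincipal ultrafilter on the set of $a$. Then (\ref{close}) holds, and Theorem \ref{limit} gives an equivalence $\Phi$. It restricts to an equivalence between the categories $\cA^{\le s}$ and $\cA'^{\le s}$ of subquotients of sums of copies of $X^{\otimes s}$ and $X'^{\otimes s}$.

The category $\Rep(G_n)^{\le s}$ consists of the modules over the image $\Gamma$ of $kG_n$ in $\End(X_n^{\otimes s})$. Let $P^s_n=\Gamma\epsilon$ be its smallest projective generator, where $\epsilon$ is an idempotent. The dimension of $\epsilon X_n^{\otimes s}$ is the length of $X_n^{\otimes s}$ over $\bar k$, so it is bounded. Since $P^s_n$ embeds in $\Hom_k(\epsilon X_n^{\otimes s},X_n^{\otimes s})$, the sequence $P^s=(P^s_n)$ lies in $\cA^{\le s}$. It is a projective generator there.

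It follows that $\Phi(P^r)$ is a projective generator of $\cA'^{\le r}$. It has the same indecomposable summands as $(P^r_{n'})$, so almost all of its terms are projective generators of $\Rep(G_{n'})^{\le r}$. The algebra $\End(P^r)\cong\End(\Phi P^r)$ is finite, so it is the endomorphism algebra of almost every term on either side. Morita theory now gives equivalences $\Phi_{n,n'}$ for almost all pairs.

A finite diagram in $\cA^{\le r}$ is presented by finitely many matrices over $\End(P^r)$. So $\Phi_{n,n'}$ agrees with $\Phi$ on any such diagram for almost all pairs. This gives property 1. For property 2, apply it to $P^s$, to $P^{r-s}$ and to their tensor product, together with their endomorphisms. That suffices because both sides are exact in $M$ and $N$. Thus almost none of our pairs is a counterexample, a contradiction. \epf

\section{Applications and further questions}

Below, \emph{eventually periodic} means periodic for large $n$, with period dividing $e\ell^a$ for some $a$.

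\subsection{Decomposition numbers and ranks}

\begin{corollary}\label{numeric}
For finitely many stable families, the matrix of their composition multiplicities over $\bar k$ is eventually periodic, up to the order of the simple modules. Their socle series and their decompositions into indecomposable summands are eventually periodic in the same sense.
\end{corollary}

\pf Extend scalars in Theorem \ref{main}. The categories there are closed under subquotients, so they compute all of these invariants. \epf

This applies to ordinary characters. For a fixed partition $\lambda$, the unipotent character of $GL_n(q)$ labeled by $(n-|\lambda|,\lambda)$ is a fixed integer combination of permutation characters on flags of subspaces of bounded dimension. These permutation modules are stable families, so its decomposition numbers are eventually periodic.

The same holds for the theta lift to $Sp_{2n}(q)$, $q$ odd, of a fixed irreducible character $\pi$ of the orthogonal group of $x_1^2+\dots+x_j^2$. Indeed, over a sufficiently large ring $\mathcal O$ of $\ell$-adic integers, this group acts on $\omega_n^{\otimes j}=\mathcal O[L_n\otimes\F^j]$ through $\F^j$. The $\pi$-isotypic sublattices are saturated and $G_n$-stable, and they form a $VIC$-submodule. By Proposition \ref{stable} their reductions form a stable family.

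\begin{corollary}
Let $T$ be a uniform matrix. There is an $a$ such that, for large $n$ in each residue class modulo $e\ell^a$, the rank of $T$ over $k$ is a polynomial in $q^n$.
\end{corollary}

\pf The image of $T$ and the modules $I(\sigma)$ are stable families for the linear groups. By Proposition \ref{length} and the Fourier transform, for large $n$ the class of the image is an integer combination of the $[I(\sigma)_n]$, with $\sigma$ in a fixed finite set. By Theorem \ref{main} the same combination works for all large $n'$ in the residue class of $n$. Each $\dim I(\sigma)_n$ is a polynomial in $q^n$. \epf

In particular this describes the $\ell$-rank of any incidence matrix between subspaces of fixed dimensions in a projective or polar space, where incidence means a fixed relative position. Indexing rows and columns by bases instead of subspaces makes such a matrix uniform and does not change its rank.

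\subsection{Cohomology of $VIC$- and $SI$-modules}

\begin{theorem}\label{ext}
Let $M$ and $N$ be stable families, for example finitely generated $\cC$-modules. For every $i$, the dimension of $\Ext^i_{G_n}(M_n,N_n)$ is eventually periodic. In particular so is that of $H^i(G_n,N_n)$.
\end{theorem}

\pf This Ext group is dual to $H_i(G_n,M_n\otimes N_n^*)$. As in the proof of Theorem \ref{main}, it is enough to work along an ultrafilter satisfying (\ref{close}). We show that for every $K\in\cA$, the ultraproducts $H_i(G,K)$ and $H_i(G',\Phi K)$ have the same finite dimension.

Choose $c$ as in Proposition \ref{bar}. Write $C^c_{a,b}(K)=k[Y_{a,b}(V_n)]\otimes K$, where $Y_{a,b}(V_n)$ is the set of tuples $(S_0,\dots,S_a;g_1,\dots,g_b)$. Let $G_n$ act on these tuples by transport of structure, and diagonally on the tensor product. The map to the bar complex is equivariant, and inner automorphisms act trivially on group homology. So $H_i(C^c(K))$ is $H_i(G,K)$ with the trivial action.

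Every tuple has the form $f(y)$ with $f\in\Emb(V_c,V_n)$ and $y\in Y_{a,b}(V_c)$. By Proposition \ref{stable}, $k[Y_{a,b}(V_n)]$ is thus a quotient of a finite sum of copies of $k[\Emb(V_c,V_n)]$ by a $G_n$-stable image of a uniform matrix. The differentials are sums of maps
$$f(y)\otimes m\mapsto\pm f(y_1)\otimes h_fm,$$
where the tuple $y_1$ and the element $h\in G_c$ do not depend on $f$. Present $K$ as a subquotient of a sum of tensor powers of $X$. By Lemma \ref{action} the differentials are then induced by Hecke operators.

So $C^c(K)$ is a complex in $\cA$, and by Theorem \ref{limit} the functor $\Phi$ takes it to $C^c(\Phi K)$. The two homology objects have the same finite length. The actions are trivial, so length equals dimension. \epf

For the cohomology of $VI$-modules, eventual periodicity is the theorem of \cite{NSS}. For a symplectic example, consider the level $p$ congruence subgroup of the mapping class group of a genus $n$ surface with one boundary component. Putman and Sam \cite{PS} showed that its $j$-th homology with coefficients in $k$ is a finitely generated $SI$-module. The composition multiplicities and the cohomology of these $Sp_{2n}(p)$-modules are therefore eventually periodic in the genus.

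\subsection{The analog of Deligne's conjecture}\label{deligne}

Let $\cU$ be a nonprincipal ultrafilter on the natural numbers. Let $\Rep(G_\cU)$ be the category of subquotients of finite sums of tensor powers of $X_\cU=(X_n)$ in the ultraproduct along $\cU$. It is pre-Tannakian by Proposition \ref{length}. Put
$$t(\cU)=\lim_\cU q^n\in\Z_\ell^\times.$$

\begin{theorem}\label{classify}
There is a symmetric tensor equivalence $\Rep(G_\cU)\cong\Rep(G_{\cU'})$, taking $X_\cU$ to $X_{\cU'}$ and each Hecke operator to itself, if and only if $t(\cU)=t(\cU')$.
\end{theorem}

\pf Write $t=t(\cU)$ and $t'=t(\cU')$. If $t=t'$, any ultrafilter on pairs with projections $\cU$ and $\cU'$ satisfies (\ref{close}). The pullback functor $\Rep(G_\cU)\to\cA$ is fully faithful because morphism spaces are finite, and it preserves simple objects. By Lemma \ref{embed} it is an equivalence. The same holds for $\cU'$, so Theorem \ref{limit} applies.

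Conversely, suppose there is such an equivalence. As in \cite{Harman}, the dimensions of the exterior powers of $k[V]$ determine the $\ell$-adic limit $|V_0|t^2$ of $|V_n|$. Hence $t'=\pm t$. If $\ell=2$, the closed subgroup generated by $q$ is isomorphic to $\Z_2$ and does not contain $-1$, so we are done. For odd $\ell$ it remains to recover $t$ modulo $\ell$.

In the linear, orthogonal and unitary cases, let $Q(v)$ be $\xi(x)$, the quadratic form, or the hermitian norm, respectively. Let $\psi_0$ be a nontrivial additive character of its field of values. The Hecke operator $[v]\mapsto\psi_0(Q(v))[v]$ has trace $q^n$ times the Gauss sum of $V_0$. That Gauss sum is nonzero in $k$, so the trace determines $t$ modulo $\ell$.

In the symplectic case consider the Hecke operators on $k[V_n^\ell]$ given by
$$T_i[v_1,\dots,v_\ell]=\sum_{w\in V_n}\psi(\langle w,v_i\rangle)\,[v_1,\dots,v_i+w,v_{i+1}-w,\dots,v_\ell].$$
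For any $q$, define operators on $k[L_n]$ by $\tau(x,\xi)[y]=\psi(\xi(y))[x+y]$. They form a basis of $\End(k[L_n])$ and satisfy $\tau(w)\tau(v)\tau(w)^{-1}=\psi(\langle w,v\rangle)\tau(v)$. The operator $\sum_w\tau(w)\otimes\tau(w)^{-1}$ is $q^n$ times the swap of the two factors. Identify $k[V_n^\ell]$ with $\End(k[L_n^\ell])$ by
$$[v_1,\dots,v_\ell]\mapsto\kappa^{-1}\tau(v_1)\otimes\dots\otimes\tau(v_\ell),\quad\text{where }\tau(v_1)\cdots\tau(v_\ell)=\kappa\,\tau(v_1+\dots+v_\ell).$$
Then $T_i$ becomes $q^n$ times left multiplication by the transposition $(i,i+1)$.

Along $\cU$, the operators $t^{-1}T_i$ therefore make $k[V^\ell]$ a sum of copies of the $S_\ell$-module $k[L^\ell]$. This is the direct sum of a projective module and the nonzero trivial module spanned by the constant tuples. So its invariants are strictly larger than the image of $\sum_{s\in S_\ell}s$. If $t'=-t$, then along $\cU'$ the same operators give this action twisted by the sign character. There the invariants equal the image of $\sum_ss$. An exact equivalence respecting the $T_i$ cannot do this, so $t'=t$. \epf

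\noindent\textbf{Remark:} In a symplectic space, the number of ways to extend a tuple by a vector with prescribed linear relations and inner products is a polynomial in $q^{2n}$. So $t$ and $-t$ give the same composition law for maps between the modules $k[V^r]$, even over $\Z_\ell$. When $e$ is even both values occur. The last part of the proof uses only these modules, and it shows that the same complex of permutation modules is exact for one value and not for the other.

\subsection{Some open directions}

\noindent\textbf{Explicit periods:} Theorem \ref{pseudo} is effective, but our proof of Theorem \ref{main} gives no bound on $a$. By analogy with symmetric groups we expect the period to grow only linearly with $r$.

\medskip

\noindent\textbf{Uniqueness:} The construction of $\Phi$ involves the choice of a maximal ideal of $A$. We do not know whether $A$ is already simple.

\medskip

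\noindent\textbf{Defining characteristic:} When $\ell=p$ the length of $k[V_n]$ is unbounded, so Theorem \ref{main} fails. It still makes sense to ask whether Theorems \ref{pseudo} and \ref{ext} have analogs. The averaging in Proposition \ref{step} would need a replacement.

\end{document}
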